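# The BCOV invariant is a derived invariant up to a constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the logarithmic derivative of the BCOV invariant of a projective Calabi–Yau manifold is computed by an explicit genus-one invariant of its derived category. Consequently, the BCOV invariants of two fibrewise derived equivalent families have constant ratio, in every dimension. The constant need not be 1: we construct derived equivalent fourfolds with trivial canonical bundle for which it is $3^8$.

## 1. Introduction

A *Calabi–Yau manifold* is a connected smooth complex projective variety $X$ with trivial canonical bundle. Let $n=\dim X$, and choose a holomorphic volume form $\Omega$ and a Kähler metric $g$. The BCOV invariant [BCOV, FLY, EFM1] is defined by

$$
\begin{aligned}
\log\tau(X)={}&\sum_{p,q}(-1)^{p+q}pq\,\log{\det}'\square^{p,q}+\sum_k(-1)^kk\log\operatorname{covol}H^k(X,\mathbb Z)\\
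&-\frac1{12}\int_X\log\frac{|\Omega|^2}{\|\Omega\|_{L^2}^2}\;c_n(X,g).
\end{aligned}\tag{1.1}
$$

Here $\square$ is the Dolbeault Laplacian, and covolumes are taken modulo torsion in the $L^2$ metric. The result depends only on $X$. The powers of $2\pi$ by which conventions differ play no role below.

Mirror symmetry predicts that $\log\tau$ generates the genus-one Gromov–Witten invariants of the mirror. Homological mirror symmetry therefore predicts that its variation is determined by $D^b(X)$.

### Previous results

* Fu and Zhang [FZ] proved that $\tau$ is a birational invariant.
* Maillot and Rössler [MR] treated derived equivalent threefolds with $h^{1,0}=h^{2,0}=0$ defined over a subfield of $\mathbb C$. They showed that a power of the ratio of the invariants is the absolute value of an element of that field.
* Costello [C2] and Căldăraru–Tu [CT2] constructed categorical enumerative invariants, and Amorim–Tu [AT] proved their Morita invariance. A genus-one invariant of elliptic curves was computed in [CT1]. Shen and Tu [ST] proved the holomorphic anomaly equations for threefolds, and raised the comparison with BCOV torsion.
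* For specific families, $\tau$ has been identified with the Gromov–Witten series of projective hypersurfaces [FLY, EFM2] and with a Landau–Ginzburg torsion [TY].

The anomaly equation determines $\log\tau$ only up to a pluriharmonic function, the *holomorphic ambiguity*. The comparisons for specific families remove it by studying the boundary of moduli. We remove it by an argument that is local on $X$.

### New results

In §2 we define a linear form $\theta_{X,\Omega}$ on $HH_{n-2}(X)$, using the $A_\infty$-structure of $D^b(X)$ and the Hodge splitting. Its defining formula is, up to normalization, that of the genus-one, one-point invariant of Costello and Căldăraru–Tu.

**Theorem A.** There is a constant $a_n\neq0$, depending only on $n$, with the following property. Let $\mathcal X\to S$ be a smooth projective family of Calabi–Yau $n$-folds over a complex manifold. Let $X=X_s$, and let $\mu\in H^1(X,T_X)$ be the Kodaira–Spencer class of $\xi\in T^{1,0}_sS$. Then
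$$\xi\log\tau=a_n\,\theta_{X,\Omega}(\iota_\mu\Omega).$$

**Theorem B.** Let $\mathcal X$ and $\mathcal Y$ be smooth projective families of Calabi–Yau manifolds over a connected complex manifold $S$. If $D^b(X_s)\simeq D^b(Y_s)$ for every $s$, then $\tau(X_s)/\tau(Y_s)$ is constant.

**Theorem C.** There are derived equivalent Calabi–Yau fourfolds $X$ and $Y$ with $\tau(X)=3^8\,\tau(Y)$.

Theorem B applies to non-birational partners, such as the Pfaffian and Grassmannian threefolds [BC]. It implies that derived equivalent degenerations have the same BCOV asymptotics up to a constant factor.

Theorem C shows that Theorem B cannot be improved to an equality. The fourfolds have $b_1=2$, and we do not determine the constant for simply connected manifolds.

The proof of Theorem A has two parts. We first express both sides as the same regularized trace plus a local integral (§§3–5). On the categorical side this is done by restricting to skyscraper sheaves. We then show by invariant theory that the local integrals agree (§6). The use of formal coordinates follows Kapranov [Ka], and the use of a universal parametrix is in the spirit of Toledo–Tong [TT].

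Throughout, "universal" means depending only on $n$. Apart from Koszul signs, every sign written $\pm$ is universal, and its value is never needed.

## 2. The categorical invariant

### 2.1 Cyclic models in families

A *base* is a stack $S$ over $\mathbb C$ together with a flat commutative dg algebra $R$ in $\mathrm{QCoh}(S)$. We require that $R$ lies in degrees $\ge0$, that it resolves $\mathcal O_S$, and that $R^0$-modules have no higher cohomology. The basic example is $R=\mathbb C$.

A dg $R$-module is *minimal* if it is a finite iterated extension of modules $R\otimes N[k]$, with $N$ a vector bundle, and its differential vanishes modulo $R^{>0}$. Hom complexes out of minimal modules compute derived Homs on $S$. By induction on the Postnikov tower, every module whose total cohomology is a vector bundle has a minimal model.

A *Calabi–Yau category* over $R$ is a minimal $A_\infty$-model $\mathcal A$ of a dg category with finitely many objects, together with a cyclic cocycle $\operatorname{tr}$ of degree $-n$. The cocycle may take values in a line bundle. We require $\operatorname{tr}(ab)$ to be a perfect pairing on cohomology.

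**Lemma 2.1.** Every Calabi–Yau category is canonically $A_\infty$-isomorphic to a cyclic $A_\infty$-category. The construction commutes with base change and with passage to full subcategories.

*Proof.* This is the Darboux theorem of [KS, §10]; we check that no choices are needed.

Consider functionals on nonempty closed words in $\mathcal A[1]$, with the bar differential $Q$. Cyclic cochains are their quotient by commutators. Closed noncommutative 2-forms are identified with commutators by $da\,db\mapsto[a,b]$.

Lift $\operatorname{tr}$ by cyclic averaging and apply $Q$. This gives a $Q$-invariant closed 2-form $\sigma$. Its constant term $\sigma_0$ is nondegenerate, because modulo $R^{>0}$ it is the given pairing.

Write $\sigma-\sigma_0=d\alpha$ using the Euler vector field. Solve $\iota_{v_t}(\sigma_0+t\,d\alpha)=-\alpha$ and integrate the formal vector field $v_t$. This transforms $\sigma$ into $\sigma_0$, so the transformed $A_\infty$-structure is cyclic. Each step commutes with base change, and with setting to zero the variables that involve a deleted object. ∎

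**Lemma 2.2.** Let a dg category over $R$ have two objects, morphism complexes admitting minimal models, and a nondegenerate cyclic trace class. Any Calabi–Yau models of its two endomorphism algebras, representing the restrictions of that class, extend to a Calabi–Yau model of the category.

*Proof.* Choose minimal models of the two mixed morphism complexes. Construct the products $m_k$ and the quasi-isomorphism $(F_k)$ by induction on $k$. For each sequence of objects, the equation for $(m_k,F_k)$ asks for a primitive of a cocycle in the Hom complex from a minimal module to $\operatorname{Cone}(F_1)$. This complex is acyclic. For constant sequences of objects, use the prescribed solutions.

Restriction of cyclic cochains to the two endomorphism algebras is surjective. So the trace can be changed by a coboundary to have the prescribed restrictions. ∎

### 2.2 The genus-one relation

Let $\mathcal A$ be cyclic, and let $V=V(\mathcal A)$ be its Hochschild complex. Adjoining the chains $1^+[a_1|\cdots|a_k]$, for $k\ge1$ and a formal unit $1^+$, gives a quasi-isomorphic complex $V^+$ carrying Connes' operator $B$.

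The Mukai pairing $M\in(V^+\otimes V^+)^\vee$ is induced by the Hom bifunctor. By [Sh, Prop. 5.22] it has the form
$$M(a,b)=\sum\pm\operatorname{Str}\big(c\mapsto m(\dots,a_0,\dots,m(\dots,c,\dots,b_0,\dots),\dots)\big).$$
The cyclic pairing identifies $V^\vee$ with shifted Hochschild cochains. Their cup product gives a chain map $\cup:(V\otimes V)^\vee\to V^\vee$.

We use the ribbon graph calculus of [C1, KS, WW]. A ribbon graph with one boundary component and one leg $\ell$ defines a functional on $V^+$ as follows.

* Place $a_0$ on the leg, and distribute $a_1,\dots,a_k$ in order among the corners in all possible ways.
* Place the cyclic tensors $\langle m(\cdots),\cdot\rangle$ at the vertices and the inverse pairing on the edges, and contract.
* A leg labelled $1^+$ contributes only at a trivalent vertex with no other insertion, and then erases that vertex.

By the $A_\infty$-relations, the differential of this functional is the sum over expansions of a vertex into an edge.

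The signs are those of an orientation of $\det(\text{edges})\otimes(\det H_1)^{\otimes(n+1)}$. In genus one with one boundary component, the intersection form orients $H_1$. So for every $n$ an orientation is just an ordering of the edges.

Write a graph by listing the cyclic order at each vertex, and set
$$
\begin{aligned}
e&=(\ell,a,d)(a,b,c)(d,b,c),& x&=(\ell,a,b)(a,c,b,c),\\
y&=(\ell,a,b,c)(a,b,c),& h&=(\ell,a,b,a,b).
\end{aligned}
$$
Order the edges alphabetically.

**Lemma 2.3.** With $\epsilon=\pm e$, $\eta=\pm h/2$ and $c=\pm1/12$, the functional $\epsilon$ is a cocycle on $V^+$, and on $V$ we have
$$\epsilon=\cup M,\qquad \cup\big((B^*\otimes1)M\big)+c\,B^*\epsilon=d\eta.\tag{2.1}$$
All these constructions commute strictly with base change and with restriction to full subcategories.

*Proof.* The graph $e$ is trivalent, so it is a cocycle. The pairing $M$ is the circle with one leg on each side, and $\cup$ joins its two legs to a new trivalent vertex. The result is $e$.

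Applying $B^*\otimes1$ to $M$ erases one vertex and places both legs at the other. Hence $\cup((B^*\otimes1)M)=\pm x$.

Likewise, $B^*e$ is the theta graph $(a,b,c)(a,b,c)$ with the leg placed in any of its six corners. The automorphism group $\mathbb Z/6$ permutes the corners transitively, and acts on the edges by even permutations. Hence $B^*e=\pm6y$.

Finally, expand $h$, placing the new edge first in the ordering. Splitting off the consecutive pairs $(\ell,a),(a,b),(b,a),(a,b),(b,\ell)$ gives $-x,\,y,\,-y,\,y,\,-x$. Thus $dh=y-2x$, which proves (2.1).

The input chain determines the objects on both sides of every edge. This gives the compatibility with full subcategories. ∎

### 2.3 Definition and Morita invariance

Let $R=\mathbb C$, and suppose given a null-homotopy $s$ of $B^*$, so that $[d,s]=B^*$. By (2.1),
$$\theta=\big[\cup((s\otimes1)M)+c\,s\epsilon-\eta\big]\in HH_{n-2}(\mathcal A)^\vee\tag{2.2}$$
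is well defined. It is the difference of two null-homotopies of the same cocycle, and it depends on $s$ only up to homotopy.

For a category with a generator, define $\theta$ using a cyclic model of the generator's endomorphism algebra. By Lemmas 2.1 and 2.2, any two such models are full subcategories of one cyclic category. Both inclusions are quasi-isomorphisms on Hochschild complexes and preserve (2.1). So $\theta$ depends only on the category, the trace class and the homotopy class of $s$.

For $\operatorname{Perf}(X)$, the Hochschild–Kostant–Rosenberg (HKR) map identifies the mixed Hochschild complex with $(A^{*,*}(X),\bar\partial,\partial)$. Here $A^{p,q}$ has homological degree $p-q$. The identification respects pullbacks, products and Chern characters [Ke, TV, We].

We take the trace $M(\Omega,-)$ on $HC_{-n}=H^n(\mathcal O_X)$, and the null-homotopy
$$s=\bar\partial^*\square^{-1}\partial.$$
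Its homotopy class is the one given by the Hodge decomposition, and is independent of the metric. This defines $\theta_{X,\Omega}$.

**Lemma 2.4.** An equivalence $\Phi:D^b(X)\to D^b(Y)$ satisfies $\theta_{Y,\Phi_*\Omega}\circ\Phi_*=\theta_{X,\Omega}$.

*Proof.* By Orlov's theorem [O], $\Phi$ has a kernel $\mathcal K$ and hence a dg lift. It preserves $M$, and therefore the traces.

On negative cyclic homology, $\Phi_*$ is the composite of pullback, multiplication by $\operatorname{ch}\mathcal K$, and the pushforward $\pi_*$ along $X$. Apply this description to the identity functor. Since $\operatorname{ch}\mathcal O_\Delta=\Delta_*\operatorname{td}_X^{-1}$, we find that $\pi_*$ is integration against $\operatorname{td}_X$. Thus
$$\Phi_*(a)=p_{Y*}\big(p_X^*(a\operatorname{td}_X)\operatorname{ch}\mathcal K\big)\tag{2.3}$$
in de Rham cohomology. This correspondence is a sum of classes of type $(p,p)$. It therefore preserves the grading by $p-q$, and hence the class of $s$. ∎

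## 3. Restriction to points

### 3.1 Formal geometry

Let $G$ be the group of automorphisms of the formal $n$-disc that fix the origin and have constant Jacobian. Then $G=GL_n\ltimes\exp\mathfrak n$, where $\mathfrak n=\prod_{k\ge2}\mathfrak n_k$ and $\mathfrak n_k\subset S^kT^*\otimes T$ is the space of divergence-free vector fields of degree $k$. Put
$$K=\Lambda^nT^*,\qquad W=T^*\otimes K.$$
The cohomology of a $G$-module $N$ is computed by the continuous cochain complex $C(N)=C^*(\mathfrak n,N)^{GL_n}$.

**Lemma 3.1.** If $q<n$, there is no nonzero continuous $GL_n$-equivariant map $\mathfrak n^{\otimes q}\to W$. In particular, $C^{n-1}(W)=0$. Every element of $C^n(K)$ factors through $\Lambda^n\mathfrak n_2$.

*Proof.* By Weyl's invariant theory, an equivariant map is a combination of contractions of the $q$ upper indices with lower indices. Of the remaining lower indices, $n$ are antisymmetrized. Each factor is symmetric in its lower indices, so these $n$ indices must come from distinct factors. Hence $q\ge n$. The last assertion follows from the action of scalar matrices. ∎

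The pair $(X,\Omega)$ defines a map $X\to BG$. Choose formal holomorphic coordinates $z_x:(X,x)\to(T_xX,0)$ that are tangent to the identity, make $\Omega$ constant, and depend smoothly on $x$. Their $\bar\partial$-derivative in $x$ is a form $\varpi\in A^{0,1}(X,\mathfrak n)$.

The pullback of $N$ has Dolbeault complex $A^{0,*}(X,N)$, with differential twisted by $\varpi$. Pullback of cochains is $\kappa\mapsto\kappa(\varpi)$.

Let $\widehat\Omega$ be the $G$-module of formal holomorphic forms. Consider the diagrams
$$
\begin{aligned}
A^{*,*}(X\times X)&\xrightarrow{\ j\ }A^{0,*}(X,\widehat\Omega\hat\otimes\widehat\Omega)\longleftarrow C(\widehat\Omega\hat\otimes\widehat\Omega),\\
A^{*,*}(X,K)&\xrightarrow{\ j\ }A^{0,*}(X,\widehat\Omega\otimes K)\longleftarrow C(\widehat\Omega\otimes K),
\end{aligned}\tag{3.1}
$$
where $j$ is holomorphic Taylor expansion. In the second row, $j$, $\partial$ and $s$ are defined using the trivialization of $K_X$ by $\Omega$.

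Let $\mathcal F_2$ and $\mathcal F_1$ be the homotopy fibre products of the two rows. Their elements are triples, with
$$d(\alpha,\nu,\kappa)=\big(\bar\partial\alpha,\ j\alpha-\kappa(\varpi)-\bar\partial\nu,\ d\kappa\big).$$
Write $|_0$ for evaluation at the origin of the disc, so that $(j\alpha)|_0=\alpha$ in the second row.

We identify forms with functionals, and kernels with operators, by the pairing
$$(a,b)=(-1)^p\int_X a\wedge b,\qquad a\in A^{p,*}.$$
Both $\partial$ and contraction with polyvector fields are graded self-adjoint for this pairing.

The same formula, with the residue in place of the integral, pairs local cohomology classes at a point. The global and local pairings together define a class $\mathbf 1\in H(\mathcal F_2)$. Its global component is the kernel of the identity. Its other components record that the composite
$$R\Gamma_x(\Omega^p)\to R\Gamma(X,\Omega^p)\to\widehat\Omega^p_x\tag{3.2}$$
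is the map forgetting supports on the formal disc, which is pulled back from $BG$.

Let $m:\mathcal F_2\to\mathcal F_1$ be restriction to the diagonal, followed by
$$\iota_\phi\Omega\otimes\iota_\psi\Omega\longmapsto\iota_{\phi\wedge\psi}\Omega\otimes\Omega.$$
For $\mu\in A^{0,1}(T_X)$ and a smooth kernel $\mathsf e$ of type $(n+1,n-1)$, self-adjointness of contractions gives
$$\int_X\mu\cdot m(\mathsf e)=\pm\operatorname{Str}(\iota_\mu\mathsf e).\tag{3.3}$$
It suffices to check this on kernels of rank one. Here the dot is the contraction $T\otimes W\to K$.

### 3.2 A Dolbeault formula for θ

A subscript 1 means that an operator acts on the first variable.

**Proposition 3.2.** Let $(\mathsf k,\nu,\kappa)$ represent $\mathbf 1$. The functional $\mu\mapsto\theta_{X,\Omega}(\iota_\mu\Omega)$ on $H^1(T_X)$ is Serre dual to a nonzero universal multiple of the class of
$$m(s_1\mathsf k)+c\,s\,m(\mathsf k)\pm\big(m\partial_1\nu+c\,\partial m\nu\big)\big|_0\ \in A^{0,n-1}(X,W).$$

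*Proof.* **Step 1: compatible cyclic models.** Make $BG$ a base using the de Rham algebra of the affine space $G/GL_n$. Make $X$ a base using the relative de Rham algebra of the fibre product of $X\times_{BG}BGL_n$ with a Jouanolou torsor over $X$. This fibre product is an affine scheme, and its fibres over $X$ are affine spaces. We obtain maps of bases $\operatorname{Spec}\mathbb C\leftarrow X\to BG$.

Let $E$ be a vector bundle generating $\operatorname{Perf}(X)$. Over the base $X$, consider the two objects $E\boxtimes\mathcal O$ and $\mathcal O_\Delta$. Their morphism complexes have locally free cohomology.

The endomorphism algebra of the first object is constant. That of the second is pulled back from the algebra $R\operatorname{End}_{\widehat{\mathcal O}}(\mathbb C)$ on $BG$. So is its trace, which is the residue with values in $K^{-1}$.

Lemmas 2.1 and 2.2 give a cyclic category $\mathcal C$ over $X$ whose two endomorphism algebras are pulled back from cyclic algebras $A$ over $\mathbb C$ and $\mathcal P$ over $BG$. Since $E$ generates, we get a diagram
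$$V(A)^\vee\to(V(A)_X)^\vee\xleftarrow{\ \sim\ }V(\mathcal C)^\vee\to(V(\mathcal P)_X)^\vee\leftarrow V(\mathcal P)^\vee,\tag{3.4}$$
and a similar one for $V\otimes V$. By Lemma 2.3, the elements $M,\epsilon,\eta$ are strictly compatible throughout. Hence (2.1) holds in the homotopy limits of these diagrams. The operation $\cup$ and the elements $\epsilon,\eta$ have degree $-1$ in the trace, which accounts for the twist by $K$ in (3.1).

**Step 2: the operations in geometric terms.** We work in derived dg categories, so naturality includes the homotopies.

The operations $B$, $M$ and $\cup$ are bar models of intrinsic constructions. For $\cup$, this construction is composition of endomorphisms of the diagonal bimodule, transported by $\phi\mapsto\operatorname{tr}(\phi\cap-)$. The cyclic pairing gives this same identification. Indeed, each $V$ has homology in degrees $\ge-n$, so functionals of degree $-n$ have no homotopies. They form a one-dimensional space for each of $A$, $\mathcal C$ and $\mathcal P$, and the two identifications induce the same pairing on cohomology. We may therefore compute the operations on categories of perfect complexes.

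*The complexes and $B$.* The HKR map is a natural map of sheaves, compatible with $B$, products and completion. By localization [Ke], it identifies $V(\mathcal P)_X\to V(\mathcal C)$ with the family of maps
$$\bigoplus_pR\Gamma_x(\Omega^p)[p]\longrightarrow\bigoplus_pR\Gamma(X,\Omega^p)[p].$$
The identification of the source is functorial in the formal disc, so it is defined on $BG$. Serre duality and local duality now identify (3.4) and its tensor square with (3.1). They identify $B^*$ with $\pm\partial$.

*The pairing.* Both globally and with supports, $M(a,b)=\pi_*(a^\vee\wedge b)$, where duality acts by $(-1)^p$ on $\Omega^p$. Take inputs of form degrees $p$ and $p'$. If $p+p'>n$, their product vanishes. If $p+p'=n$, it lands in $R\Gamma(\Omega^n)[n]$ or $R\Gamma_x(\Omega^n)[n]$.

These complexes lie in cohomological degrees $\le0$, so maps from them to the structure sheaf of the base have no homotopies. On them, $\pi_*$ is the integral or the residue, normalized to send the class of a point to 1. Thus $M\in H(\mathcal F_2)$ has no component of holomorphic degree less than $n$. Its component of degree $n$ is a nonzero universal multiple of $\mathbf 1$.

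*The product.* The sheaf of polydifferential Hochschild cochains is an algebra that acts $\mathcal O$-linearly on the sheaf of Hochschild chains, compatibly with restriction and completion. This action identifies it with the $\mathcal O$-dual $\bigoplus_a\Lambda^aT[-a]$ of the chains. By the dualities above, its derived global sections and its completion at $x$ are the global and local Hochschild cohomology algebras.

Hence, in all terms of (3.1), $\cup$ is restriction to the diagonal followed by one natural $\mathcal O$-linear product. The component $\Lambda^aT\otimes\Lambda^bT\to\Lambda^{k}T$ of this product has Ext-degree $a+b-k$. It vanishes for $k>a+b$. For $k=a+b$ it is a map of sheaves, namely the wedge product. So $\cup$ equals $m$ plus terms that give forms of higher holomorphic degree.

**Step 3: eliminating η.** We need only the part of (2.1) and (2.2) of holomorphic degree one. Both $\partial$ and $s$ raise holomorphic degree by one. So only $\mathbf 1$ and $m$ contribute.

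Put $D=m\partial_1+c\,\partial m$. After dividing by a universal constant, (2.1) reads
$$D(\mathsf k,\nu,\kappa)=d(\eta_0,\eta_1,\eta_2),$$
and $\theta$ is represented by $m(s_1\mathsf k)+c\,s\,m(\mathsf k)-\eta_0$.

Evaluate the middle component of this relation at the origin. We have $\eta_2|_0\in C^{n-1}(W)$, which vanishes by Lemma 3.1. Hence $\eta_0=\pm(D\nu)|_0$ modulo exact forms. ∎

## 4. The Green kernel

### 4.1 Natural forms

Fix a Kähler metric, with Kähler form $\omega$. In Bochner normal coordinates at $x$, its potential is
$$z\cdot\bar z+\sum_{|I|,|J|\ge2}g_{I\bar J}\frac{z^I\bar z^J}{I!\,J!}.$$
In the same coordinates, $\Omega$ is a constant multiple of $e^{f(z)}dz_1\cdots dz_n$, where $f=\sum_{|I|\ge1}f_Iz^I/I!$.

A tensor is *natural* if it is given by a universal $U(n)$-equivariant polynomial in the variables $g_{I\bar J}$, $f_I$ and $\bar f_{\bar J}$. A series is natural if its coefficients are. Covariant derivatives of natural tensors are natural, and so are the local heat kernel coefficients and their jets [Gi].

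Any finite set of values of these variables occurs on a product of elliptic curves. To see this, change coordinates to make $\Omega$ constant, and cut off the higher terms of the potential in a small ball. Hence a natural tensor that vanishes on all Calabi–Yau manifolds is zero as a polynomial.

From now on we take for $z_x$ the Bochner coordinates multiplied by
$$\Big(n\int_0^1t^{n-1}e^{f(tz)}dt\Big)^{1/n}.$$
This radial correction makes $\Omega$ constant, and the resulting form $\varpi$ is natural.

For a $\bar\partial$-closed $\mu\in A^{0,1}(T_X)$, define a function $u_\mu$ and a number $\mathcal S(\mu)$ by
$$s(\iota_\mu\Omega)=-u_\mu\Omega,\qquad \mathcal S(\mu)=\operatorname{f.p.}\int_0^\infty\operatorname{Str}\big(\iota_\mu\partial\bar\partial^*e^{-t\square}\big)\,dt,$$
where f.p. is the finite part at $t=0$. The form $\iota_\mu\Omega+u_\mu\Omega$ is closed and orthogonal to $\Omega$.

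A *local term* is a functional of the form
$$\mu\longmapsto\int_Xu_\mu F(\varpi)+\int_X\mu\cdot Q,\tag{4.1}$$
where $F\in C^n(K)$ is universal and $Q$ is a natural $W$-valued $(0,n-1)$-form.

### 4.2 A natural representative of 1

Let $\Pi$ be the harmonic projector.

**Lemma 4.1.** There is a smooth kernel $\mathsf r$ such that $\operatorname{Str}(\iota_\mu\partial\mathsf r)=\mathcal S(\mu)$ and such that $\mathbf 1$ has a representative $(\Pi+\bar\partial\mathsf r,\nu,\kappa)$ with $\nu$ natural and $\kappa$ universal.

*Proof.* Let $\mathsf g=\int_0^\infty\bar\partial^*e^{-t\square}dt$. Take the Taylor series of the integrand along the diagonal, and integrate it termwise using finite parts. By Borel's lemma, there is a smooth kernel $\mathsf r$ with the resulting Taylor series. The trace identity holds by construction.

Put $\mathsf p=\mathsf g-\mathsf r$ and $\mathsf k=\Pi+\bar\partial\mathsf r$. Then $\bar\partial\mathsf p=\delta_\Delta-\mathsf k$ as currents.

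For an integer $k$, the integral $\int_0^1t^{k-1}e^{-\rho/t}dt$ differs from the termwise finite part of its series in $\rho$ by $\rho^k(a_k+b_k\log\rho)$, with constants $a_k,b_k$. Apply this to the heat expansion, with $\rho$ proportional to the squared distance. It follows that $\mathsf p$ has a natural asymptotic expansion with coefficients in the complex
$$\mathcal E=\mathbb C[z,\bar z,r^{-2},\log r^2][d\bar z]^{\wedge},\qquad r^2=z\cdot\bar z,$$
completed by homogeneous degree. Smooth forms have expansions in the subcomplex $\mathcal E_0=\mathbb C[[z,\bar z]][d\bar z]$.

Let $GL_n$ act on $\bar z$ contragrediently, and let $\mathfrak n$ act on $z$ only. On $X\times X$, use $\bar\partial\bar z$ as the generator $d\bar z$. Since $\bar\partial z=\varpi(z)$, taking expansions is a chain map to $A^{0,*}(X,\mathcal E)$.

Before completion, $\mathcal E$ is the relative de Rham complex of $\{z\cdot\bar z\ne0\}\to\mathbb A^n\setminus0$, with a logarithm adjoined. The fibres are $\mathbb G_m\times\mathbb A^{n-1}$, so this complex computes $H^*(\mathbb A^n\setminus0,\mathcal O)$. Therefore the homotopy fibre $\mathcal L$ of $\mathcal E_0\to\mathcal E$ has cohomology only in degree $n$, equal to $H^n_0(\mathcal O)$.

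The identity $1=\sum z_i\bar z_i/r^2$ makes the Koszul complex of $z$ acyclic on $\mathcal E$. Hence the map $R\Gamma_0(\mathcal O)\to\mathcal E_0$ has an $\mathcal O$-linear lift to $\mathcal L$, unique up to a contractible choice. The same argument applies to actual forms on $X\times X\setminus\Delta$ that admit such expansions. By uniqueness, these models of local cohomology are compatible with taking expansions and with pullback from $BG$. We can therefore use them to compute (3.2).

We now have two representatives of the canonical isomorphism $H^n_x(\Omega^p)[-n]\to R\Gamma_x(\Omega^p)$.

* On $BG$, choose a representing cocycle in $C\big(\operatorname{Hom}(H^n_0(\Omega^p),\mathcal L\otimes_{\widehat{\mathcal O}}\widehat\Omega^p)\big)$. Its $\mathcal E_0$-component, at $\bar z=d\bar z=0$, defines $\kappa$.
* On $X$, an element $\beta\in H^n_x(\Omega^p)$ acts on the variable $x$ as a holomorphic differential operator. Send $\beta$ to $(\beta\mathsf k,\pm\beta\mathsf p)$. The current $\beta\mathsf p$ makes this cohomologous to $(\beta\delta_\Delta,0)$, compatibly with the global homotopy $\mathsf p$ between $\mathsf k$ and the identity.

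After pulling back the first and expanding the second, both are natural cocycles of degree $n$. They induce the same map on fibrewise cohomology, which is concentrated in degree $n$. Filtering by form degree on $X$, and using a $GL_n$-equivariant contraction of $\mathcal L$, shows that they differ by a natural coboundary. The $\mathcal E_0$-component of its primitive, at $\bar z=d\bar z=0$, is the required $\nu$. ∎

**Proposition 4.2.** A nonzero universal multiple of $\theta_{X,\Omega}(\iota_\mu\Omega)$ equals $\mathcal S(\mu)$ plus a local term.

*Proof.* Insert the representative of Lemma 4.1 in Proposition 3.2. The term involving $\nu$ is natural.

We have $s_1\Pi=0$ and $[\bar\partial,s]=\partial$. Hence $m(s_1\mathsf k)=-m(\partial_1\mathsf r)$ modulo exact forms. By (3.3), this contributes $\pm\mathcal S(\mu)$.

The cocycle condition gives $m(\mathsf k)=F(\varpi)+\bar\partial Q_0$, where $F=m(\kappa)|_0$ and $Q_0=m(\nu)|_0$. Modulo exact forms, $s\bar\partial Q_0=-\partial Q_0$, which is natural. Finally, transposing $s$ gives $\int\mu\cdot sF(\varpi)=\pm\int u_\mu F(\varpi)$. ∎

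## 5. Variation of the torsion

Keep the setting of Theorem A, and choose $\omega$ in a positive multiple of the polarization class. Call a Beltrami form $\mu$ *symmetric* if $\iota_\mu\omega=0$. The next computation goes back to [BCOV].

**Proposition 5.1.** For every symmetric representative $\mu$ of the Kodaira–Spencer class of $\xi$, the derivative $\xi\log\tau$ equals $\pm\mathcal S(\mu)$ plus a local term. The local term is given by the same $F$ and $Q$ for all families.

*Proof.* Take a real path with tangent $\xi+\bar\xi$, and extend $\omega$ to Kähler forms with constant class. Moser's argument trivializes the family along the path so that $\omega$ is constant. The variation of complex structure is then a symmetric Beltrami form.

Every symmetric representative arises in this way. Indeed, two of them differ by $\bar\partial v$, where $\iota_v\omega$ is $\bar\partial$-closed. The flow of $v+\bar v$ changes $\omega$ by an exact real $(1,1)$-form. By the $\partial\bar\partial$-lemma, this can be absorbed in the chosen family of Kähler potentials.

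We differentiate the three terms of (1.1).

*The determinants.* Identify the bigraded spaces of forms along the path by unitary maps with derivative $\iota_\mu+\overline{\iota_\mu}$. Conjugating $d$ by these maps shows that the variation of $\bar\partial$ is $\dot{\bar\partial}=\pm[\partial,\iota_\mu]$.

The kernels of the Laplacians have constant dimension. So, up to a local heat coefficient, the first term of (1.1) varies by
$$\operatorname{f.p.}\int_0^\infty\operatorname{Str}\big(pq\,\dot\square\,e^{-t\square}\big)\,dt.$$
The part of $\dot\square$ that is linear in $\mu$ is $[\dot{\bar\partial},\bar\partial^*]$. Moving $\bar\partial^*$ around the supertrace removes the factor $q$. The operator $\partial$ commutes with $\square$ and anticommutes with $\bar\partial^*$, so moving it around removes the factor $p$. What remains is $\pm\mathcal S(\mu)$. After integration by parts, the heat coefficient has the form $\int\mu\cdot Q$.

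*The covolumes.* These are constant. Since $[\omega]$ is fixed, the Hodge metric is a constant bilinear form composed with the Weil operator, whose determinant is $\pm1$.

*The last term.* Normalize the volume forms so that $\dot\Omega=\iota_\mu\Omega+u_\mu\Omega$. The logarithm then varies by $2\operatorname{Re}u_\mu$. The variation of $c_n$ is the exterior derivative of a natural expression linear in $\mu$ and $\bar\mu$. Since $d\log|\Omega|^2$ is natural, it contributes a term $\int\mu\cdot Q$.

It remains to treat $\int u_\mu c_n$. The 2-jets of the coordinates $z_x$ define a connection on $T_X$ whose Atiyah form is given by the quadratic part of $\varpi$. This connection differs from the Chern connection by a natural $(1,0)$-form. Hence $c_n=F(\varpi)+\bar\partial Q_0$, with $F\in C^n(K)$ and $Q_0$ natural. Since $\bar\partial(u_\mu\Omega)=-\partial\iota_\mu\Omega$, integration by parts shows that $\int u_\mu c_n$ is a local term.

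This proves the real part of the assertion. Applying it to $i\xi$ and $i\mu$ proves the imaginary part. ∎

## 6. The local terms agree

### 6.1 A Poincaré lemma

A natural $(0,q)$-form with values in a holomorphic tensor bundle has *weight* $w$ if replacing $g$ by $\lambda g$ multiplies it by $\lambda^{-w}$. By $U(1)$-invariance, weights can be computed from the assignments
$$w(g_{I\bar J})=|J|-1,\qquad w(f_I)=0,\qquad w(\bar f_{\bar J})=|J|,\qquad w(d\bar z)=-1.$$
The natural forms of a given type and weight form a finite-dimensional space.

**Lemma 6.1.**

(a) A closed natural $(0,q)$-form of positive weight, with $q<n$, is $\bar\partial$ of a natural form.

(b) Let $F\in C^n(K)$, and let $Q$ be a natural $W$-valued $(0,n-1)$-form of weight zero. If $\partial F(\varpi)=\bar\partial Q$, then $F=0$ and $Q$ is $\bar\partial$ of a natural form.

*Proof.* Let $\mathsf U$ be the span of the variables, and filter natural forms by polynomial degree. The associated graded differential is $\bar\partial_0=\sum d\bar z_j\,\partial_{\bar j}$. The derivation $\partial_{\bar j}$ appends the index $\bar j$ to $g_{I\bar J}$ and to $\bar f_{\bar J}$. Differentiating $\log|\Omega|^2=f+\bar f-\log\det g+\text{const}$ gives
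$$\partial_{\bar j}f_I=-\sum_ig_{Ii\,\bar i\bar j}.$$

Let $\mathsf P$ be the free $\mathbb C[\partial_{\bar1},\dots,\partial_{\bar n}]$-module spanned by symbols $g_{I\bar J}$ and $\bar f_{\bar J}$, with $|I|\ge2$ and $J$ arbitrary. Sending $f_I$ to $-\sum_ig_{Ii\,\bar i}$ embeds $\mathsf U$ in $\mathsf P$ as a submodule.

The quotient $\mathsf N=\mathsf P/\mathsf U$ has weights $\le0$. Its weight-zero part is spanned by $\bar f_\emptyset$ and by the $g_{I\bar i}$ modulo traces. Thus
$$\mathsf N_0=\mathbb C\oplus\mathfrak n^*.$$

The module $S^r\mathsf U$ has the resolution
$$S^r\mathsf P\to S^{r-1}\mathsf P\otimes\mathsf N\to\cdots\to\mathsf P\otimes\Lambda^{r-1}\mathsf N\to\Lambda^r\mathsf N.$$
The tensor product of a free module with any module is free for the diagonal action. So every term except the last is projective, and has $\bar\partial_0$-cohomology only in degree $n$. Consequently the connecting map
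$$H^{q-r}(\Lambda^r\mathsf N[d\bar z])\longrightarrow H^q(S^r\mathsf U[d\bar z])\tag{6.1}$$
is bijective for $q<n$ and injective for $q=n$.

The left side has weights at most $-(q-r)$, and vanishes if $q<r$. Hence there is no cohomology of positive weight for $q<n$. Tensor with the coefficient representation, take $GL_n$-invariants, and remove the lowest polynomial degree repeatedly. This proves (a).

In weight zero, the left side of (6.1) vanishes unless $q=r$, and then it lies in $\Lambda^q\mathsf N_0$. By Lemma 3.1, there is therefore no invariant $W$-valued cohomology of weight zero in degree $n-1$.

Now take $F$ and $Q$ as in (b). The form $\partial F(\varpi)$ has polynomial degree at least $n$. By the vanishing just proved, we may subtract exact forms from $Q$ until it also has polynomial degree at least $n$. The leading term of $\partial F(\varpi)$ is then $\bar\partial_0$-exact. We compute its class.

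Differentiating the Bochner coordinates in their centre shows that the linear part of $\varpi$ is
$$\bar\partial_0\operatorname{pr}\Big(\sum g_{I\bar i}\frac{z^I}{I!}\frac{\partial}{\partial z_i}\Big),$$
where $\operatorname{pr}$ projects onto divergence-free fields along radial fields. For $p_i\in\mathsf P$ of weight zero, the map (6.1) sends $[p_1]\wedge\dots\wedge[p_n]$ to a nonzero universal multiple of $\bar\partial_0p_1\cdots\bar\partial_0p_n$. To leading order, the holomorphic derivative in direction $k$ appends $k$ to $I$.

It follows that the class of the leading term, in direction $k$, comes from the cochain
$$(v_1,\dots,v_{n-1},v)\longmapsto F\big(v_1,\dots,v_{n-1},\partial v/\partial z_k\big),\qquad v_i\in\mathfrak n_2,\ v\in\mathfrak n_3.$$
By injectivity of (6.1), this cochain vanishes.

For $n\ge2$, the fields $\partial v/\partial z_k$ span a nonzero subrepresentation of the irreducible representation $\mathfrak n_2$, so they span $\mathfrak n_2$. For $n=1$, we have $\mathfrak n=0$. In both cases $F=0$.

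Thus $Q$ is closed. The vanishing in degree $n-1$ then shows that it has a natural primitive. ∎

### 6.2 Proof of Theorem A

By Propositions 4.2 and 5.1, there are universal $a_n\ne0$, $F$ and $Q$ such that
$$\xi\log\tau-a_n\theta_{X,\Omega}(\iota_\mu\Omega)=\int_Xu_\mu F(\varpi)+\int_X\mu\cdot Q\tag{6.2}$$
for every symmetric representative $\mu$. Rescaling the metric changes only the term containing $Q$. So we may replace $Q$ by its component of weight zero.

For a vector field $v$ of type $(1,0)$, we have $u_{\bar\partial v}=\pm\operatorname{div}_\Omega v$. Integration by parts shows that the right side of (6.2), evaluated on $\bar\partial v$, is
$$\int_Xv\cdot\big(\pm\partial F(\varpi)\pm\bar\partial Q\big)=\int_X\iota_v\omega\wedge Z.\tag{6.3}$$
This identity defines a natural $(n,n-1)$-form $Z$ of weight one.

Suppose that $\iota_v\omega=\bar\partial\varphi$ for a smooth complex function $\varphi$. Then $\bar\partial v$ is symmetric. Applying (6.2) to the trivial family shows that (6.3) vanishes. Since $\varphi$ is arbitrary, $\bar\partial Z=0$. By Lemma 6.1(a), $Z=\bar\partial Z_1$ with $Z_1$ natural.

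Subtract the functional $\pm\int\iota_\mu\omega\wedge Z_1$ from $\int\mu\cdot Q$. This does not affect symmetric $\mu$, and it makes (6.3) vanish for all $v$. The new $Q$ has weight zero and satisfies $\partial F(\varpi)=\pm\bar\partial Q$.

By Lemma 6.1(b), $F=0$ and $Q$ is exact. Since $\bar\partial\mu=0$, the right side of (6.2) vanishes. ∎

### 6.3 Proof of Theorem B

Take any ball in $S$, and trivialize the cohomology local systems over it. For each $s$, choose an equivalence with kernel $\mathcal K_s$. The rational class $\operatorname{ch}\mathcal K_s$ takes only countably many values. By Baire's theorem, one value is taken on a set that is dense in a smaller ball.

Being a Hodge class is a closed condition. So on the smaller ball, formula (2.3) defines a flat isomorphism $\Psi:H^*(X_s)\to H^*(Y_s)$ that preserves $p-q$.

Choose a holomorphic family of volume forms $\Omega$ on the $X_s$, and put $\Omega'=\Psi\Omega$. Differentiate along $\xi$ and take the components with $p-q=n-2$. This gives
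$$\Psi(\iota_\mu\Omega)=\iota_{\mu'}\Omega',$$
where $\mu$ and $\mu'$ are the two Kodaira–Spencer classes.

At the points of the dense set, Lemma 2.4 and Theorem A give $\xi\log\tau(X_s)=\xi\log\tau(Y_s)$. The original ball was arbitrary, so $d\log(\tau(X_s)/\tau(Y_s))$ vanishes on a dense subset of $S$. By continuity it vanishes everywhere. ∎

## 7. Proof of Theorem C

### 7.1 The fourfolds

Let $\zeta=e^{2\pi i/3}$ and $L_1=L_2=L_3=\mathbb Z[\zeta]$. Put
$$L_0=L_1\oplus L_2\oplus L_3,\qquad v=\frac{(1,1,1)}{\sqrt{-3}},\qquad L=L_0+\mathbb Zv.$$
Let $\Gamma\cong(\mathbb Z/3)^2$ be the group of diagonal matrices of determinant one whose entries are powers of $\zeta$. It preserves $L$, so it acts on $A=\mathbb C^3/L$ and on the dual abelian variety $\widehat A$.

Let $\Gamma$ act on an elliptic curve $C$ by translations, through an isomorphism $\Gamma\cong C[3]$. Set
$$X=(C\times\widehat A)/\Gamma,\qquad Y=(C\times A)/\Gamma.$$
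The actions are free and preserve volume forms, so $X$ and $Y$ are Calabi–Yau fourfolds. They are dual abelian schemes over $C/\Gamma$. Hence they are derived equivalent, by Mukai's theorem [Mu].

Use flat invariant metrics, dual to each other on $A$ and $\widehat A$, such that $A$ and $C/\Gamma$ have volume one. The last term of (1.1) then vanishes.

### 7.2 The determinants agree

On the covering torus, the contribution of $\gamma\in\Gamma$ to $\operatorname{Str}(pq\,e^{-t\square})$ is proportional to its heat trace on functions, multiplied by
$$\partial_a\partial_b\big[\det(1-a\gamma)\det(1-b\bar\gamma)\big]_{a=b=1}.$$
The determinants are taken on the four-dimensional cotangent space.

If $\gamma$ has eigenvalue 1 on the tangent space of $A$, this factor vanishes. Otherwise $\gamma$ fixes only the constant Fourier mode on $A$ and on $\widehat A$, and the heat trace is that of $C$. So the first term of (1.1) is the same for $X$ and $Y$.

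### 7.3 Reduction to one lattice computation

The Leray spectral sequence of $X\to C/\Gamma$ has $E_2^{ij}=H^i(\mathbb Z^2,\Lambda^jL)$. Its differential is killed by 2, using fibrewise multiplication by $-1$. It is also killed by 9, by transfer from $C\times\widehat A$. Hence it vanishes.

The resulting filtration on integral cohomology splits. Indeed, $E_2^{0j}$ is free. The remaining extension class is killed by 2, while the torsion of $E_2^{1j}$ is a 3-group.

Let $v_{ij}$ be the logarithm of the covolume of $E_2^{ij}$ modulo torsion, and put $t_j=v_{0j}-v_{1j}+v_{2j}$. For $Y$, the lattice $\Lambda^jL$ is replaced by $\Lambda^jL^*\cong\Lambda^{6-j}L$. Therefore
$$\log\frac{\tau(X)}{\tau(Y)}=\sum_j(-1)^j(2j-6)\,t_j=-4t_2.\tag{7.1}$$
Here we used $t_0=t_1=0$, and the relation $t_{6-j}=-t_j$ given by Poincaré duality.

### 7.4 Computation of $t_2$

The rational invariants of $\Lambda^2L$ are spanned by $N=\bigoplus_i\Lambda^2L_i$. Put $w=3v$. For $x\in L_0$, let $\bar x_i\in\mathbb F_3$ be the reduction of $x_i$ modulo $\sqrt{-3}$.

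Every element of $\Lambda^2L$ is congruent to some $v\wedge x$ modulo $\Lambda^2L_0$. Moreover, $v\wedge x\in\Lambda^2L_0$ if and only if $x\in3L_0+\mathbb Zw$. The projection of $v\wedge x$ to the invariants has class $(\bar x_1,\bar x_2,\bar x_3)$ in $\frac13N/N$.

**Degree 2.** The lattice is the projection of $\Lambda^2L$ to the invariants, which is $\frac13N$.

**Degree 0.** If $v\wedge x$ is congruent to an invariant element, then $w_i\otimes x_j\equiv x_i\otimes w_j$ modulo 3 for $i\ne j$. Reducing the first factor modulo $\sqrt{-3}$ gives $\bar x_i=0$. So the lattice is $N$.

**Degree 1.** Let $\gamma,\gamma'$ generate $\mathbb Z^2$. Let $\lambda_i\in\mathbb F_3^2$ record the exponents of $\zeta$ by which they act on $L_i$. The $\lambda_i$ are pairwise independent and sum to zero.

A cocycle is a pair $(b,b')$ with $(\gamma'-1)b=(\gamma-1)b'$. Write $b\equiv v\wedge x$ and $b'\equiv v\wedge x'$, and put $\alpha_i=(\bar x_i,\bar x'_i)$. We have
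$$(\gamma-1)(v\wedge x)=(\gamma v-v)\wedge\gamma x+v\wedge(\gamma-1)x.$$
Up to signs independent of $i$ and $\gamma$, the $i$-th component of $\gamma v-v$ reduces to $\lambda_i(\gamma)$, and $(\gamma-1)x_i\equiv\lambda_i(\gamma)\bar x_iw_i$ modulo 3.

Modulo $\Lambda^2L_0$, the cocycle equation therefore says that $\lambda_i\wedge\alpha_i$ is independent of $i$. When this holds, the obstruction to correcting $(b,b')$ to a cocycle by elements of $\Lambda^2L_0$ lies in the torsion of $(\Lambda^2L_0)_\Gamma$. This group is
$$\bigoplus_{i<j}(L_i\otimes L_j)_\Gamma=\mathbb F_3^3,$$
via reduction of both factors. Since $w\wedge L_0$ maps to zero, the obstruction is $\pm(\lambda_i\wedge\alpha_j-\lambda_j\wedge\alpha_i)_{i<j}$.

Thus $\alpha$ comes from a cocycle exactly when the matrix $(\lambda_i\wedge\alpha_j)$ is symmetric with constant diagonal. This matrix determines $\alpha$, and it ranges over all matrices with zero column sums. Over $\mathbb F_3$, these conditions say that all entries are equal. There are three solutions, so the lattice in degree 1 contains $N^{\oplus2}$ with index 3.

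We conclude that $t_2=\log3-\log27=-2\log3$. By (7.1), $\tau(X)=3^8\,\tau(Y)$. ∎

## References

* [AT] L. Amorim, J. Tu, *On the Morita invariance of categorical enumerative invariants*, arXiv:2209.02744.
* [BCOV] M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, *Kodaira–Spencer theory of gravity and exact results for quantum string amplitudes*, Comm. Math. Phys. 165 (1994).
* [BC] L. Borisov, A. Căldăraru, *The Pfaffian–Grassmannian derived equivalence*, J. Algebraic Geom. 18 (2009).
* [CT1] A. Căldăraru, J. Tu, *Computing a categorical Gromov–Witten invariant*, Compos. Math. 156 (2020).
* [CT2] A. Căldăraru, J. Tu, *Effective categorical enumerative invariants*, arXiv:2404.01499.
* [C1] K. Costello, *Topological conformal field theories and Calabi–Yau categories*, Adv. Math. 210 (2007).
* [C2] K. Costello, *The partition function of a topological field theory*, J. Topol. 2 (2009).
* [EFM1] D. Eriksson, G. Freixas i Montplet, C. Mourougane, *BCOV invariants of Calabi–Yau manifolds and degenerations of Hodge structures*, Duke Math. J. 170 (2021).
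* [EFM2] D. Eriksson, G. Freixas i Montplet, C. Mourougane, *On genus one mirror symmetry in higher dimensions and the BCOV conjectures*, Forum Math. Pi 10 (2022).
* [FLY] H. Fang, Z. Lu, K.-I. Yoshikawa, *Analytic torsion for Calabi–Yau threefolds*, J. Differential Geom. 80 (2008).
* [FZ] L. Fu, Y. Zhang, *Motivic integration and birational invariance of BCOV invariants*, Selecta Math. 29 (2023).
* [Gi] P. Gilkey, *Invariance Theory, the Heat Equation, and the Atiyah–Singer Index Theorem*, 2nd ed., CRC Press, 1995.
* [Ka] M. Kapranov, *Rozansky–Witten invariants via Atiyah classes*, Compos. Math. 115 (1999).
* [Ke] B. Keller, *On the cyclic homology of ringed spaces and schemes*, Doc. Math. 3 (1998).
* [KS] M. Kontsevich, Y. Soibelman, *Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry*, Lecture Notes in Phys. 757 (2009).
* [MR] V. Maillot, D. Rössler, *On the birational invariance of the BCOV torsion of Calabi–Yau threefolds*, Comm. Math. Phys. 311 (2012).
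* [Mu] S. Mukai, *Fourier functor and its application to the moduli of bundles on an abelian variety*, Adv. Stud. Pure Math. 10 (1987).
* [O] D. Orlov, *Equivalences of derived categories and K3 surfaces*, J. Math. Sci. 84 (1997).
* [ST] Y. Shen, J. Tu, *B-model categorical enumerative invariants and holomorphic anomaly equations*, arXiv:2606.07960.
* [Sh] N. Sheridan, *Formulae in noncommutative Hodge theory*, J. Homotopy Relat. Struct. 15 (2020).
* [TY] X. Tang, J. Yan, *The genus-one B-model Calabi–Yau/Landau–Ginzburg correspondence*, arXiv:2610.33984.
* [TV] B. Toën, G. Vezzosi, *Algèbres simpliciales $S^1$-équivariantes, théorie de de Rham et théorèmes HKR multiplicatifs*, Compos. Math. 147 (2011).
* [TT] D. Toledo, Y. L. L. Tong, *A parametrix for $\bar\partial$ and Riemann–Roch in Čech theory*, Topology 15 (1976).
* [WW] N. Wahl, C. Westerland, *Hochschild homology of structured algebras*, Adv. Math. 288 (2016).
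* [We] C. Weibel, *The Hodge filtration and cyclic homology*, K-Theory 12 (1997).
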